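# The consistency of $\mathfrak p(\kappa)<\mathfrak t(\kappa)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malliaris and Shelah proved that $\mathfrak p=\mathfrak t$. We show that their theorem does not extend to any uncountable regular cardinal $\kappa$. Over a model of GCH, a $<\kappa$-directed closed, $\kappa^+$-cc forcing gives $\mathfrak p(\kappa)=\kappa^{+\omega}$ and makes $\mathfrak t(\kappa)$ any prescribed larger regular cardinal. Given an inaccessible above $\kappa$, the two numbers can be distinct and both regular. They can also differ when $\kappa$ is supercompact. This answers two questions of Fischer, Montoya, Schilhan and Soukup.

## 1. Introduction

Let $\kappa$ be regular and uncountable, and write $A\subseteq^*B$ if $|A\setminus B|<\kappa$. A family of subsets of $\kappa$ has the *strong intersection property* (SIP) if any fewer than $\kappa$ of its members have an intersection of size $\kappa$. A *pseudo-intersection* of the family is a set $E\in[\kappa]^\kappa$ such that $E\subseteq^*A$ for every member $A$. A *tower* is a well-ordered $\subseteq^*$-decreasing sequence with the SIP and no pseudo-intersection.

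The cardinal $\mathfrak p(\kappa)$ is the least size of a family with the SIP and no pseudo-intersection, and $\mathfrak t(\kappa)$ is the least length of a tower. The latter is regular, and
$$\kappa^+\le\mathfrak p(\kappa)\le\mathfrak t(\kappa)\le\mathfrak b(\kappa)\le 2^\kappa .$$
The inequality $\mathfrak t(\kappa)\le \mathfrak b(\kappa)$ is due to Shelah and Spasojević [7], who also showed that it can be strict.

Malliaris and Shelah [6] proved that the classical cardinals $\mathfrak p$ and $\mathfrak t$ are equal. For uncountable $\kappa=\kappa^{<\kappa}$, Garti [4] proved that $\mathfrak p(\kappa)=\mathfrak t(\kappa)$ if $\mathfrak p(\kappa)=\kappa^+$ or $\operatorname{cf}(2^\kappa)\le\kappa^{++}$. He also proved that $\operatorname{cf}\mathfrak p(\kappa)\ne\kappa$. Ben-Neria and Garti [2] record the consistency of $\mathfrak p(\kappa)<\mathfrak t(\kappa)$ as an open problem. It is the central problem of Fischer, Montoya, Schilhan and Soukup, who ask whether equality holds for all $\kappa$, or at least for large cardinals [3, Questions 5.1 and 5.2]. We show that neither is provable.

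**Theorem 1.** Let $\kappa<\lambda<\chi$ be uncountable cardinals with $\kappa^{<\kappa}=\kappa$ and $\chi^{<\chi}=\chi$. Suppose that $\lambda$ is a limit cardinal, that $\mu^{<\kappa}<\lambda$ for all $\mu<\lambda$, and that one of the following holds:

- **(A)** $\operatorname{cf}\lambda<\kappa$;
- **(B)** $\lambda$ is regular;
- **(C)** $\kappa<\operatorname{cf}\lambda<\lambda$ and $\chi=\lambda^+$.

Then there is a $<\kappa$-directed closed, $\kappa^+$-cc poset which forces
$$\mathfrak p(\kappa)=\lambda<\mathfrak t(\kappa)=2^\kappa=\chi .$$

**Corollary 2.**

1. Assume GCH, and let $\kappa>\omega$ and $\chi>\kappa^{+\omega}$ be regular. Some cofinality-preserving extension satisfies $\mathfrak p(\kappa)=\kappa^{+\omega}$ and $\mathfrak t(\kappa)=\chi$. In particular, $\mathfrak p(\aleph_1)<\mathfrak t(\aleph_1)$ is consistent relative to ZFC.
2. Relative to an inaccessible cardinal, it is consistent that $\mathfrak p(\aleph_1)<\mathfrak t(\aleph_1)$ and both are regular.
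3. Relative to a supercompact cardinal, it is consistent that $\mathfrak p(\kappa)<\mathfrak t(\kappa)$ for a supercompact $\kappa$.
4. Assume GCH and let $\kappa>\omega$ be regular. A cardinal $\lambda>\kappa$ is the value of $\mathfrak p(\kappa)$ in some $<\kappa$-closed, cofinality-preserving extension if and only if $\operatorname{cf}\lambda\neq\kappa$.

**A correction to the literature.** Cases (A) and (C) contradict the assertion in [3, Corollary 3.4] that $\mathfrak p(\kappa)$ is always regular. All references to [3] are to its arXiv version. The argument there has two gaps.

- The verification of the SIP in Claim 2.9 picks an ordinal in $\mathfrak p(\kappa)\setminus\sup I$ for a set $I$ of size $<\kappa$. For the full sequence, this presupposes $\operatorname{cf}\mathfrak p(\kappa)\ge\kappa$.
- The higher Bell theorem is applied to the posets of Claims 2.13 and 3.2. It requires that a decreasing sequence have a lower bound in a centered piece determined by the pieces of its terms. In those posets the pieces are given by the stems, but the value of a limit stem at its top point depends on the side conditions.

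Also, the introduction of [4] announces $\operatorname{cf}\mathfrak p(\kappa)>\kappa$, but its abstract states, and its Claim 4.1 proves, only $\operatorname{cf}\mathfrak p(\kappa)\ne\kappa$.

**The idea.** We add sets $A_\alpha$ ($\alpha<\lambda$) with the SIP, together with Mathias-like generics for all smaller families and all towers of length $<\chi$. As in [3, Section 4], the aim is to keep the $A_\alpha$ as a witness for $\mathfrak p(\kappa)$.

The new ingredient is a further kind of coordinate, called a *guard*. A guard carries a sequence of reservoirs $R_m$ of conditions, where $R_m$ is indexed by ordinals $\alpha$ below a regular cardinal $\theta_m$. It demands that for every large $k<\kappa$ and all sufficiently large $m$, the generic filter contain a condition of $R_m$ whose index $\alpha$ satisfies $k\notin A_\alpha$. A suitable guard refutes any proposed pseudo-intersection of the $A_\alpha$.

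The conditions that a guard brings in also restrict the Mathias generics, and might stop them from growing. By a pigeonhole argument, however, a single tower or small family is obstructed by only boundedly many reservoirs, and the guard can spare those. The pigeonhole argument for towers is of the kind familiar from Baumgartner and Dordal [1]. One condition has to serve infinitely many reservoirs at once, and this is where $\kappa>\omega$ is essential.

## 2. The forcing

Fix $\kappa,\lambda,\chi$ as in Theorem 1. Let $\nu=\operatorname{cf}\lambda$ in case (A) and $\nu=\omega$ otherwise, so that $\nu<\kappa$. The letter $m$ ranges over $\nu$, and *almost all $m$* means all sufficiently large $m<\nu$. Smaller conditions are stronger.

We define five kinds of *objects*: seeds, tasks, promises, frames and guards. Each object has a *stage* $\beta<\chi$ and is tagged with its kind and stage. Every guard is attached to a frame of the same stage. Objects other than frames are called *coordinates*.

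A *precondition* $p$ consists of a *height* $h_p<\kappa$ and a function, also written $p$, on a set of fewer than $\kappa$ coordinates, such that:

- for a seed $\alpha$, $p(\alpha)$ is a subset of $h_p$;
- for a task $\xi$, $p(\xi)$ is a partial function from $h_p$ to $\kappa$;
- for a promise or guard $o$, $p(o)$ is an ordinal $\le h_p$, called its *starting time*.

We put $q\le p$ if $h_q\ge h_p$, $\operatorname{dom}q\supseteq\operatorname{dom}p$, and on $\operatorname{dom}p$ we have, in the three cases respectively,
$$q(\alpha)\cap h_p=p(\alpha),\qquad q(\xi)\restriction h_p=p(\xi),\qquad q(o)=p(o).$$

A *condition* is a precondition that obeys the promise rule and the guard rule below. Objects and their rules are defined by recursion on the stage.

The objects of stage $0$ are the *seeds* $\alpha<\lambda$. Now let $0<\beta<\chi$. Say that a condition is *below stage $\beta$* if all its coordinates have stage $<\beta$. At stage $\beta$ we create all objects fitting the following descriptions.

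### Tasks and promises

A *task* $\xi$ of stage $\beta$ consists of:

- a cardinal $\ell(\xi)$, which is either less than $\lambda$ (then $\xi$ is *short*) or regular with $\lambda\le\ell(\xi)<\chi$ (then $\xi$ is *long*);
- for each $i<\ell(\xi)$, a set $W^\xi_i$ of at most $\kappa$ pairs $(x,s)$, where $x<\kappa$ and $s$ is a condition below stage $\beta$;
- if $\xi$ is long, for all $i<j<\ell(\xi)$, a set $J^\xi_{ij}$ of at most $\kappa$ conditions below stage $\beta$.

With $\xi$ we create the *promises* $(\xi,i)$ for $i<\ell(\xi)$. In case (C) there are no long tasks.

**Promise rule.** If $(\xi,i)\in\operatorname{dom}p$, then $\xi\in\operatorname{dom}p$. Moreover, whenever $y\ge p(\xi,i)$ and $p(\xi)(y)=x$, there is $(x,s)\in W^\xi_i$ with $p\le s$ and $h_s\le y$.

Thus $W^\xi_i$ names a subset of $\kappa$, and the promise says that from its starting time on, every value taken by $\xi$ is already known to lie in that set.

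### Closed sets

Let $N$ be a set of objects containing no guards. A coordinate is *supported by* $N$ if it belongs to $N$ or is a guard whose frame belongs to $N$. Let $\mathbb P_N$ be the set of conditions all of whose coordinates are supported by $N$. Put $I_\xi(N)=\{i:(\xi,i)\in N\}$. Call $N$ *closed* if:

- **(N1)** whenever $(\xi,i)\in N$, we have $\xi\in N$, and all conditions occurring in $W^\xi_i$ lie in $\mathbb P_N$;
- **(N2)** whenever $\xi$ is long and $i<j$ lie in $I_\xi(N)$, we have $J^\xi_{ij}\subseteq\mathbb P_N$;
- **(N3)** whenever a frame $\langle N_m,\theta_m:m<\nu\rangle$ belongs to $N$, every $N_m$ is a subset of $N$.

Let
$$\|N\|=|N|+\sup\{\ell(\xi):\xi\in N\text{ is a short task}\}.$$
Call $N$ *small* if $\|N\|\le\lambda$ in case (A), and if $\|N\|<\lambda$ in cases (B) and (C).

### Frames

A *frame* of stage $\beta$ is a sequence $F=\langle N_m,\theta_m:m<\nu\rangle$, where each $N_m$ is a small closed set of objects of stage $<\beta$ and each $\theta_m$ is a regular cardinal with $\kappa<\theta_m<\lambda$. We require:

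- **(F1)** for every short task $\xi$, the set $[I_\xi(N_m)]^{<\kappa}$ has size $<\theta_m$ for almost all $m$;
- **(F2)** for every long task $\xi$ and every $m$, the set $I_\xi(N_m)$ has an at most countable cofinal subset.

These requirements are automatic for tasks outside $\bigcup_mN_m$, since then $I_\xi(N_m)=\emptyset$.

An *$m$-pair* for $F$ is a pair $(\alpha,s)$ such that $\alpha<\theta_m$, $s\in\mathbb P_{N_m}$, and the seed $\alpha$ belongs to $\operatorname{dom}s$.

### Guards

A *guard* $e$ on the frame $F$ is given by a sequence $\langle R_m:m<\nu\rangle$ of *reservoirs*. Each $R_m$ is a possibly empty set of at most $\theta_m$ many $m$-pairs, whose conditions all have the same height. We require:

- **(R)** if $(\alpha,s)\in R_m$ and $q\le s$ lies in $\mathbb P_{N_m}$, then for unboundedly many $\alpha'<\theta_m$ there are $(\alpha',s')\in R_m$ and $q'\in\mathbb P_{N_m}$ with $q'\le q,s'$ and $h_{q'}=h_q$.

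**Guard rule.** If $e\in\operatorname{dom}p$, then all conditions in the reservoirs of $e$ have height at most $p(e)$. Moreover, for every $k$ with $p(e)\le k\le h_p$, for almost all $m$, there is $(\alpha,s)\in R_m$ with $p\le s$ and $k\notin p(\alpha)$.

The bound implicit in "almost all" may depend on $k$.

This completes the recursion. The witnesses $s$ in the rule for an object of stage $\beta$ are below stage $\beta$, so the definition is not circular.

Let $\mathbb P$ be the set of all conditions. Forcing always refers to $\mathbb P$. We never need any $\mathbb P_N$ to be a complete subposet.

**Lemma 3.**

1. The height of a condition can be raised without changing its function. Any seed, task or promise can be added to its domain.
2. If two conditions have the same height and agree on their common coordinates, then their union is a condition.
3. Every directed set of fewer than $\kappa$ conditions has a greatest lower bound, whose height is the supremum of their heights.
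4. Let $N$ be closed. The restriction $p\restriction N$ of a condition $p$ to the coordinates supported by $N$, with the same height, is a condition. If $p\le s\in\mathbb P_N$, then $p\le p\restriction N\le s$.
5. $\mathbb P$ is $\kappa^+$-cc and $|\mathbb P|\le\chi$.

*Proof.* A witness to either rule at an ordinal below $h_p$ remains a witness in every precondition extending $p$. Since $p(\alpha)\subseteq h_p$, the guard rule at $k=h_p$ just says that $p$ extends a condition from $R_m$ for almost all $m$. This too persists to extensions.

For (1), the witnesses for $k=h_p$ serve for all new $k$. Give a new seed or task the value $\emptyset$. Give a new promise the value $h_p$, after adding its task.

Part (2) follows from the first paragraph. So does (3), where we take coordinatewise unions. Part (4) follows from (N1) and (N3), which put all the required witnesses in $\mathbb P_N$.

For (5), a coordinate has at most $\kappa^{<\kappa}=\kappa$ possible values. By the $\Delta$-system lemma, among any $\kappa^+$ conditions there are two as in (2). Finally, each object is specified by fewer than $\chi$ earlier objects, earlier conditions and ordinals below $\chi$. Since $\chi^{<\chi}=\chi$, each stage creates at most $\chi$ objects. ∎

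Hence $\mathbb P$ preserves cofinalities and adds no sequences of ground-model sets of length $<\kappa$. Let $G$ be generic. Any fewer than $\kappa$ members of $G$ have a lower bound in $G$. By Lemma 3(4), the same holds for $G\cap\mathbb P_N$ when $N$ is closed. We use these facts freely.

Let $A_\alpha$ be the union of the sets $p(\alpha)$, and $g_\xi$ the union of the functions $p(\xi)$, for $p\in G$. A promise or guard $o$ *appears* in $G$ if it is in the domain of some $p\in G$, and then we write $t(o)=p(o)$. Every promise appears. For a set $X$ of pairs, write
$$X[G]=\{\alpha:(\alpha,s)\in X\text{ for some }s\in G\}.$$
If a guard $e$ with reservoirs $R_m$ appears in $G$, then for every $k\in[t(e),\kappa)$:
$$\text{for almost all $m$ there is $(\alpha,s)\in R_m$ with $s\in G$, $h_s\le t(e)$ and $k\notin A_\alpha$.}\tag{$*$}$$

## 3. There are enough guards and frames

**Lemma 4.** Let $R_m$ be a reservoir of a guard, let $(\alpha,s)\in R_m$, and let $q\le s$ be any condition of $\mathbb P$. For unboundedly many $\alpha'<\theta_m$ there is $(\alpha',s')\in R_m$ such that $q$ and $s'$ have a common extension of height $h_q$. Consequently $R_m[G]$ is either empty or unbounded in $\theta_m$.

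*Proof.* Apply (R) to $q\restriction N_m$, obtaining $s'$ and $q'$. The conditions $q$ and $q'$ have the same height and agree on their common coordinates. So $q\cup q'$ is the required extension. The last assertion follows by density. ∎

**Lemma 5.** Let $F$ be a frame, and for each $m$ let $X_m\in V$ be a set of $m$-pairs for $F$. Suppose $X_m[G]$ is unbounded in $\theta_m$ for almost all $m$. Then some guard on $F$ with reservoirs $R_m\subseteq X_m$ appears in $G$.

*Proof.* If $X_m[G]$ is bounded, put $R_m=\emptyset$. Otherwise, since $\theta_m>\kappa$ is regular and $\mathbb P$ is $\kappa^+$-cc, there is $X\subseteq X_m$ in $V$ such that $|X|\le\theta_m$, all conditions in $X$ have the same height, and $X[G]$ is unbounded.

Work in $V$. Call $\alpha$ *bad* if (R) fails for $X$ at some $(\alpha,s)\in X$ and some $q_\alpha\le s$ in $\mathbb P_{N_m}$. In that case, let $\gamma_\alpha<\theta_m$ strictly bound the set of those $\alpha'$ for which $s'$ and $q'$ as in (R) exist.

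Suppose unboundedly many $\alpha$ are bad. Choose a set of $\kappa^+$ bad ordinals such that $\gamma_\alpha\le\alpha'$ whenever $\alpha<\alpha'$ are in the set. By the $\Delta$-system argument, for some such $\alpha<\alpha'$ the conditions $q_\alpha$ and $q_{\alpha'}$ have the same height and agree on their common coordinates. Their union contradicts the choice of $\gamma_\alpha$.

So all bad ordinals lie below some $\gamma<\theta_m$. Then $R_m=\{(\alpha,s)\in X:\alpha\ge\gamma\}$ satisfies (R), and $R_m[G]\neq\emptyset$.

Since $\nu<\kappa$, the sequence $\langle R_m:m<\nu\rangle$ is in $V$, and it defines a guard $e$ on $F$. Choose $p\in G$ extending one condition from each nonempty $R_m$. Any $q\le p$ with $e\notin\operatorname{dom}q$ can be extended by adding $e$ with starting time $h_q$. By density, $e$ appears in $G$. ∎

**Lemma 6.** In $V$, let $\langle Z_\alpha:\alpha<\lambda\rangle$ be a sequence of subsets of $\mathbb P$, each of size at most $\kappa$. There is a frame $\langle N_m,\theta_m:m<\nu\rangle$ such that, for every $m$, we have $Z_\alpha\subseteq\mathbb P_{N_m}$ for unboundedly many $\alpha<\theta_m$.

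*Proof.* Let $\theta\in(\kappa,\lambda)$ be regular, with $\theta>\operatorname{cf}\lambda$ in case (C). We first find a small closed set $N(\theta)$ that satisfies the requirement in (F2) and has $Z_\alpha\subseteq\mathbb P_{N(\theta)}$ for unboundedly many $\alpha<\theta$.

*Cases (A) and (B).* Let $\sigma$ be the least regular cardinal $\ge\lambda$. In these cases "small" means "of size $<\sigma$". Each instance of (N1)–(N3) requires adding fewer than $\sigma$ objects. Closing off in $\omega$ steps, we see that every small set has a small closed superset.

Start with a small closed $M_0$ such that $Z_\alpha\subseteq\mathbb P_{M_0}$ for all $\alpha<\theta$. Given $M_n$, add for each long $\xi\in M_n$ a promise $(\xi,i)$ with $i\ge\sup I_\xi(M_n)$. This is possible because $\ell(\xi)\ge\sigma$ is regular. Extend the result to a small closed set $M_{n+1}$. Then $N(\theta)=\bigcup_{n<\omega}M_n$ works.

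*Case (C).* There are no long tasks, so (F2) is vacuous and any union of closed sets is closed. Since $\operatorname{cf}\lambda>\kappa$, a union of at most $\kappa$ small sets is small. It follows by induction on the stage that every object other than a guard belongs to a small closed set.

Hence each $Z_\alpha$ is contained in $\mathbb P_{M_\alpha}$ for some small closed $M_\alpha$. Since $\theta>\operatorname{cf}\lambda$, there is $\mu<\lambda$ such that $\|M_\alpha\|\le\mu$ for unboundedly many $\alpha<\theta$. Let $N(\theta)$ be the union of these $M_\alpha$. Then $\|N(\theta)\|\le\theta+\mu<\lambda$.

It remains to choose the $\theta_m$ so that (F1) holds with $N_m=N(\theta_m)$. In case (A), take them increasing and cofinal in $\lambda$. This works because $\ell(\xi)^{<\kappa}<\lambda$ for every short $\xi$.

In cases (B) and (C), choose them recursively so that
$$\theta_{m+1}>\theta_m+\|N_m\|^{<\kappa}.$$
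If a short task $\xi$ belongs to $N_n$, then $\ell(\xi)^{<\kappa}<\theta_m$ for all $m>n$, which gives (F1).

In every case $|\bigcup_mN_m|\le\lambda<\chi$. Since $\chi$ is regular, the sequence is a frame at every sufficiently large stage. ∎

## 4. A family with no pseudo-intersection

**Proposition 7.** In $V[G]$, the family $\{A_\alpha:\alpha<\lambda\}$ has the SIP and has no pseudo-intersection.

*Proof.* For the SIP, fix $u\in[\lambda]^{<\kappa}$, which lies in $V$. Let $p$ be a condition with $u\subseteq\operatorname{dom}p$, and let $\delta=h_p$. By Lemma 3(1), it suffices to find an extension of $p$ forcing $\delta\in\bigcap_{\alpha\in u}A_\alpha$.

We construct $p=p_0\ge p_1\ge\cdots$, all of height $\delta$. For each guard $e\in\operatorname{dom}p_n$ and almost all $m$, the condition $p_n$ extends a condition from the reservoir $R_m$ of $e$. Apply Lemma 4 successively to these fewer than $\kappa$ pairs $(e,m)$, taking greatest lower bounds at limits. This gives $p_{n+1}$ such that, for each of these pairs, $p_{n+1}\le s$ for some $(\alpha,s)\in R_m$ with $\alpha\notin u$.

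Let $q$ be the greatest lower bound of the $p_n$. Raise its height to $\delta+1$, and add $\delta$ to $q(\alpha)$ exactly for $\alpha\in u$. The only rules to check are the guard rules at $k=\delta$ and $k=\delta+1$. They are witnessed by the pairs with $\alpha\notin u$ just provided. This proves the SIP.

Now suppose that $E=\dot E^G\subseteq\kappa$ satisfies $E\subseteq^*A_\alpha$ for all $\alpha<\lambda$. In $V$, let $Z_\alpha$ be a maximal antichain of the open set
$$\{s:\alpha\in\operatorname{dom}s\text{ and }s\Vdash\dot E\setminus h_s\subseteq\dot A_\alpha\}.$$
The filter $G$ meets this open set, so it meets $Z_\alpha$. Take a frame given by Lemma 6, and put
$$X_m=\{(\alpha,s):\alpha<\theta_m,\ s\in Z_\alpha\cap\mathbb P_{N_m}\}.$$
Every $X_m[G]$ is unbounded in $\theta_m$. By Lemma 5, a guard $e$ with reservoirs $R_m\subseteq X_m$ appears in $G$.

Let $t(e)\le k<\kappa$. By $(*)$ there are $\alpha$ and $s\in G\cap Z_\alpha$ with $h_s\le k$ and $k\notin A_\alpha$. Since $E\setminus h_s\subseteq A_\alpha$, we get $k\notin E$. So $E$ is bounded. ∎

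## 5. Adding pseudo-intersections

Fix a task $\xi$. In $V[G]$, put $B_i=W^\xi_i[G]$ for $i<\ell(\xi)$. For $a\subseteq\ell(\xi)$, put $B(a)=\bigcap_{i\in a}B_i$, with $B(\emptyset)=\kappa$.

Say that $\xi$ is *correct* in $V[G]$ if:

- $\{B_i:i<\ell(\xi)\}$ has the SIP;
- when $\xi$ is long, for all $i<j<\ell(\xi)$ some $s\in G\cap J^\xi_{ij}$ forces $\dot B_j\setminus h_s\subseteq\dot B_i$.

We will show that the range of $g_\xi$ is a pseudo-intersection of the $B_i$ when $\xi$ is forced to be correct. The difficulty is to make this range unbounded. A condition of height $\delta$ constrains the next value of $\xi$ through its own promises, and also through the promises that its guards will bring in later. The next definition keeps track of these constraints.

### Tolerance

Fix $\delta<\kappa$ and work in $V[G]$. A promise or guard is *early* if it appears in $G$ with starting time $\le\delta$. A condition is *early* if it belongs to $G$ and has height $\le\delta$. All promises and guards in the domain of an early condition are early.

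For $x<\kappa$, we define *tolerating $x$* by recursion on stages. Only early conditions, promises and guards can tolerate $x$.

An early condition tolerates $x$ if every promise and guard in its domain does.

An early promise $o=(\eta,i)$ tolerates $x$ if:

- **(T1)** for each $y\in\operatorname{dom}g_\eta\cap[t(o),\delta)$, there is a condition $s$ tolerating $x$ with $(g_\eta(y),s)\in W^\eta_i$ and $h_s\le y$;
- **(T2)** if $\eta=\xi$, then $x\in B_i$.

An early guard $e$ with reservoirs $R_m$ tolerates $x$ if:

- **(T3)** for each $k\in[t(e),\kappa)$, for almost all $m$, there is $(\alpha,s)\in R_m$ such that $s$ tolerates $x$ and $k\notin A_\alpha$.

The next definition is made in $V$. Let $N$ be closed, and let $z$ be a condition, promise or guard. An *$N$-certificate* for $z$ is a pair $(c,a)$ such that $c\in\mathbb P_N$, $a\in[I_\xi(N)]^{<\kappa}$, and
$$c\Vdash\text{“$z$ tolerates every $x\in\dot B(a)\setminus h_c$”.}$$
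We say that the certificate is *in $G$* if $c\in G$.

A certificate remains one if we strengthen $c$ within $\mathbb P_N$ or enlarge $a$ within $[I_\xi(N)]^{<\kappa}$. So fewer than $\kappa$ many $N$-certificates in $G$ can be *merged* into a single $N$-certificate in $G$ that serves for all the $z$ concerned.

**Lemma 8.** Suppose $\xi$ is correct in $V[G]$, and let $N\in V$ be closed. Every early promise or guard supported by $N$, and every early condition in $\mathbb P_N$, has an $N$-certificate in $G$.

*Proof.* We use induction on stages, for all $N$ simultaneously.

**Conditions.** For an early $s\in\mathbb P_N$, merge certificates for the promises and guards in its domain, and strengthen the resulting condition so that it extends $s$.

**Promises.** Let $o=(\eta,i)\in N$ be early. Choose $q\in G\cap\mathbb P_N$ with $o\in\operatorname{dom}q$ and $h_q\ge\delta$. Then $q$ decides $t(o)$ and $g_\eta\restriction\delta$.

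For each $y\in\operatorname{dom}g_\eta\cap[t(o),\delta)$, the promise rule for $q$ gives a witness $s_y$. It is early, lies in $\mathbb P_N$, and is below the stage of $o$. By induction, the $s_y$ have $N$-certificates in $G$. Merge these into $(c,a)$ with $c\le q$, and add $i$ to $a$ if $\eta=\xi$. The result is a certificate for $o$.

**Guards.** Let $e$ be an early guard with reservoirs $R_m$ and frame $F=\langle N_m,\theta_m:m<\nu\rangle\in N$.

*Step 1: one index set serves unboundedly many members of a reservoir.* By $(*)$ and Lemma 4, $R_m[G]$ is unbounded in $\theta_m$ for almost all $m$. Fix such an $m$. If $\xi$ is short, take $m$ large enough that the bound in (F1) holds as well.

For each $\alpha\in R_m[G]$, choose $s_\alpha\in G$ with $(\alpha,s_\alpha)\in R_m$. This condition is early, since its height is at most $t(e)\le\delta$. By induction, applied to $N_m$, it has an $N_m$-certificate $(c_\alpha,b_\alpha)$ in $G$. We may assume $c_\alpha\le s_\alpha$.

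We claim that for unboundedly many $\alpha$ we can take $b_\alpha$ to be one fixed set $a_m$.

If $\xi$ is short, this follows from (F1) and the regularity of $\theta_m$.

If $\xi$ is long, let $a_m$ be an at most countable cofinal subset of $I_\xi(N_m)$, given by (F2). For each $i\in b_\alpha\setminus a_m$, choose $j\in a_m$ above $i$. By correctness, choose $s\in G\cap J^\xi_{ij}$ forcing $\dot B_j\setminus h_s\subseteq\dot B_i$. These conditions lie in $\mathbb P_{N_m}$ by (N2). Strengthen $c_\alpha$ within $G\cap\mathbb P_{N_m}$ so that it extends all of them. Then
$$c_\alpha\Vdash\dot B(a_m)\setminus h_{c_\alpha}\subseteq\dot B(b_\alpha),$$
so $(c_\alpha,a_m)$ is a certificate for $s_\alpha$. This proves the claim.

*Step 2: a second guard supplies certified witnesses.* For $m$ as in Step 1, let $X_m$ be the set of all $m$-pairs $(\alpha,d)$ such that $(d,a_m)$ is an $N_m$-certificate for some $s$ with $(\alpha,s)\in R_m$. This set is in $V$, because $a_m\in V$. By Step 1, $X_m[G]$ is unbounded. For the boundedly many remaining $m$, put $X_m=a_m=\emptyset$.

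By Lemma 5, a guard $e'$ on the same frame $F$, with reservoirs contained in the $X_m$, appears in $G$. It is supported by $N$, since $F\in N$. Choose $q\in G\cap\mathbb P_N$ with $e,e'\in\operatorname{dom}q$, and let $t'=q(e')$.

For each $k$ with $t(e)\le k<t'$ and almost all $m$, choose a witness $(\alpha,s)\in R_m$ to the guard rule for $e$ in $q$ at $k$. These fewer than $\kappa$ conditions $s$ are early, and by induction they have $N$-certificates in $G$. Merge those certificates into $(c,a)$, with $c\le q$ and $a\supseteq\bigcup_ma_m$.

*Step 3: $(c,a)$ is a certificate for $e$.* Let $G'$ be any generic filter containing $c$. Work in $V[G']$, and let $x\in B(a)\setminus h_c$. The guard $e$ is early, since $q\in G'$. We check (T3) at a given $k\ge t(e)$.

If $k<t'$, the witnesses chosen in Step 2 tolerate $x$. They satisfy $k\notin A_\alpha$, because $k<h_q$ and $k\notin q(\alpha)$.

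If $k\ge t'$, apply $(*)$ to $e'$. For almost all $m$ it gives $(\alpha,d)\in X_m$ with $d\in G'$, $h_d\le t'\le h_c$ and $k\notin A_\alpha$. By the definition of $X_m$, the pair $(d,a_m)$ is a certificate for some $s$ with $(\alpha,s)\in R_m$. Since $x\in B(a_m)\setminus h_d$, this $s$ tolerates $x$. ∎

### Making a task take a new value

**Proposition 9.** If $p$ forces that $\xi$ is correct, then $p$ forces that $\operatorname{ran}g_\xi$ is a pseudo-intersection of $\{B_i:i<\ell(\xi)\}$.

*Proof.* By the promise rule, $g_\xi(y)\in B_i$ whenever $y\in\operatorname{dom}g_\xi$ and $y\ge t(\xi,i)$. Hence $\operatorname{ran}g_\xi\subseteq^*B_i$ for every $i$.

For unboundedness, fix $\zeta<\kappa$ and $q\le p$ with $\xi\in\operatorname{dom}q$. We find a condition $r^*\le q$ such that $r^*(\xi)$ takes a value above $\zeta$. Let $\beta$ be the stage of $\xi$, and use tolerance with $\delta=h_q$.

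Take a generic $G$ containing $q$. Apply Lemma 8 to $q$, with $N$ the set of all objects other than guards. Since the $B_i$ have the SIP, $q$ tolerates some $x>\zeta$.

Choose $q=r_0\ge r_1\ge\cdots$ in $G$, with strictly increasing heights, so that the following holds for every promise or guard $o\in\operatorname{dom}r_n$ that tolerates $x$:

- If $o$ is a promise, $r_{n+1}$ extends a witness $s$ for each instance of (T1).
- If $o=(\xi,i)$, then $r_{n+1}$ also extends some $s$ with $(x,s)\in W^\xi_i$. Such an $s\in G$ exists by (T2).
- If $o$ is a guard, then for each $k\in[t(o),h_{r_n}]$ and almost all $m$, $r_{n+1}$ extends a witness $s$ for that instance of (T3).

Each step involves fewer than $\kappa$ members of $G$, so this is possible. Let $r\in G$ be the greatest lower bound of the $r_n$, and let $y=h_r>\delta$.

Define a precondition $r^*$ of height $y+1$ by making three changes to $r$.

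1. Delete every promise or guard of stage $\ge\beta$ that does not tolerate $x$.
2. For every task $\eta\in\operatorname{dom} r$ of stage $\ge\beta$, replace $r(\eta)$ by $r(\eta)\restriction\delta$.
3. Then set $r^*(\xi)(y)=x$.

We have $r^*\in V$, since no sequences of length $<\kappa$ were added. The definition gives:

> **(†)** If $r\le s$, and $s$ either is below stage $\beta$ or tolerates $x$, then $r^*\le s$.

Indeed, nothing below stage $\beta$ was changed. If $s$ tolerates $x$, then none of its coordinates was deleted, its height is at most $\delta$, and tasks were changed only at arguments $\ge\delta$.

In particular $r^*\le q$. It remains to check the rules for $r^*$.

*Promises and guards of stage $<\beta$.* Their witnesses in $r$ are below stage $\beta$, so they still work by (†). For a guard, the witnesses for $k=y$ also serve for $k=y+1$.

*A promise $(\eta,i)\in\operatorname{dom}r^*$ of stage $\ge\beta$.* It tolerates $x$, and $\eta\in\operatorname{dom}r^*$. At arguments of $r^*(\eta)$ below $\delta$, the chosen (T1) witnesses work by (†). The only other argument is $y$, in the case $\eta=\xi$. There we use the chosen $s$ with $(x,s)\in W^\xi_i$ and $r\le s$. It has height at most $y$ and is below stage $\beta$, so (†) applies.

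*A guard $e\in\operatorname{dom}r^*$ of stage $\ge\beta$.* It tolerates $x$, and its starting time is unchanged. For $t(e)\le k<y$, the chosen (T3) witnesses work by (†), since $r^*(\alpha)=r(\alpha)\subseteq A_\alpha$. For $k\in\{y,y+1\}$, the witnesses chosen for $k=t(e)$ work, since $r^*(\alpha)\subseteq y$.

Thus $r^*$ is a condition extending $q$ that forces $x\in\operatorname{ran}g_\xi$. It need not belong to $G$. The generic filter served only to show that such a condition exists in $V$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* By Lemma 3, $\mathbb P$ is $<\kappa$-directed closed and $\kappa^+$-cc. Counting nice names gives $2^\kappa\le\chi$ in $V[G]$. Proposition 7 gives $\mathfrak p(\kappa)\le\lambda$.

Let $\langle C_i:i<\ell\rangle\in V[G]$ have the SIP. Suppose that either $\ell<\lambda$ is a cardinal, or $\ell\in[\lambda,\chi)$ is regular and the sequence is $\subseteq^*$-decreasing. We show that it has a pseudo-intersection.

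Choose nice names $\dot C_i$ and a condition $p\in G$ forcing these assumptions. By the chain condition, each $\dot C_i$ is given by a set $W_i$ of at most $\kappa$ pairs $(x,s)$. In the second case, for $i<j<\ell$, let $J_{ij}$ be a maximal antichain of the open set
$$\{s:s\Vdash\dot C_j\setminus h_s\subseteq\dot C_i\}.$$
Every generic filter containing $p$ meets this open set, and hence meets $J_{ij}$.

These data involve fewer than $\chi$ conditions, so they define a task $\xi$ at some stage. The condition $p$ forces that $\xi$ is correct. By Proposition 9, the $C_i$ have a pseudo-intersection.

It follows that $\mathfrak p(\kappa)\ge\lambda$. Every tower has a cofinal subsequence of regular length, which is again a tower, so also $\mathfrak t(\kappa)\ge\chi$. Since $\mathfrak t(\kappa)\le2^\kappa\le\chi$, the theorem follows. ∎

*Proof of Corollary 2.* If GCH holds at and above $\kappa=\kappa^{<\kappa}$, then the arithmetic hypotheses of Theorem 1 hold for every limit cardinal $\lambda>\kappa$ and every regular $\chi>\lambda$.

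Part (1) is case (A). Part (2) is case (B), applied in a model of GCH in which $\lambda$ is inaccessible.

For (3), start with GCH and a supercompact $\kappa$. Laver's preparation [5] is a forcing of size $\kappa$ after which the supercompactness of $\kappa$ is preserved by every $<\kappa$-directed closed forcing. It preserves GCH at and above $\kappa$. Now apply case (A).

In (4), necessity is Garti's theorem that $\kappa^{<\kappa}=\kappa$ implies $\operatorname{cf}\mathfrak p(\kappa)\ne\kappa$ [4, Claim 4.1]. Sufficiency for singular $\lambda$ is given by cases (A) and (C). For regular $\lambda$, the usual $<\kappa$-support iteration of length $\lambda$, diagonalizing all SIP families of size $<\lambda$, forces $\mathfrak p(\kappa)=2^\kappa=\lambda$. ∎

In all the models of Theorem 1, $\mathfrak p(\kappa)$ is a limit cardinal. We do not know whether $\mathfrak p(\kappa)<\mathfrak t(\kappa)$ is consistent with $\mathfrak p(\kappa)$ a successor, for example $\kappa^{++}$.

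## References

1. J. E. Baumgartner and P. Dordal, *Adjoining dominating functions*, J. Symbolic Logic 50 (1985), 94–101.
2. O. Ben-Neria and S. Garti, *On configurations concerning cardinal characteristics at regular cardinals*, arXiv:1905.06067.
3. V. Fischer, D. C. Montoya, J. Schilhan and D. T. Soukup, *Towers and gaps at uncountable cardinals*, Fund. Math. 257 (2022), 141–166; arXiv:1906.00843.
4. S. Garti, *Pity on $\lambda$*, arXiv:1103.1947.
5. R. Laver, *Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing*, Israel J. Math. 29 (1978), 385–388.
6. M. Malliaris and S. Shelah, *Cofinality spectrum theorems in model theory, set theory, and general topology*, J. Amer. Math. Soc. 29 (2016), 237–297.
7. S. Shelah and Z. Spasojević, *Cardinal invariants $\mathfrak b_\kappa$ and $\mathfrak t_\kappa$*, Publ. Inst. Math. (Beograd) (N.S.) 72 (2002), 1–9.
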